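\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm}
\usepackage{a4wide}
\newcommand{\dvol}{\operatorname{dvol}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\KL}{\operatorname{KL}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\m}{{\mathfrak m}}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\begin{document}

\title[Optimal transport and the fundamental group]
{Optimal transport and the fundamental group under nonnegative
Bakry-\'Emery curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that if a complete Riemannian manifold has nonnegative
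Bakry-\'Emery Ricci tensor then every finitely generated subgroup of its
fundamental group is virtually nilpotent. Nothing is assumed about the
potential function.
\end{abstract}

\maketitle

\section{Introduction}

One of the oldest links between Ricci curvature and the fundamental group is
due to Milnor \cite{Milnor1}. If $M$ is complete and $\Ric\ge 0$ then every
finitely generated subgroup of $\pi_1(M)$ has polynomial growth. By Gromov's
theorem \cite{Gromov}, such a subgroup is virtually nilpotent. Milnor's proof
counts the points of an orbit in the universal cover, using the Bishop
inequality.

Optimal transport singles out a weaker curvature condition. Given
$f\in C^\infty(M)$, the Bakry-\'Emery tensor is $\Ric_f=\Ric+\Hess f$. It is
nonnegative exactly when the entropy relative to $e^{-f}\dvol$ is convex
along Wasserstein geodesics \cite[Chapter 17]{Villani}. A basic problem is to
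decide which topological consequences of $\Ric\ge0$ already follow from
$\Ric_f\ge 0$; see \cite{Lott2003,WW}. The Milnor-Gromov theorem is known to
extend when $M$ is closed, and more generally when $f$ is bounded. To our
knowledge it has been an open question whether any restriction on $f$ is
needed, and the answer was not known even when $|\nabla f|$ is bounded. We
show that no restriction is needed.

\begin{theorem}\label{thm1}
Let $(M,g)$ be a complete connected Riemannian manifold. Suppose that
$\Ric+\Hess f\ge0$ for some $f\in C^\infty(M)$. Then every finitely generated
subgroup of $\pi_1(M)$ is virtually nilpotent.
\end{theorem}

By Wei \cite{Wei} and Wilking \cite{Wilking}, every finitely generated
virtually nilpotent group is the fundamental group of a complete manifold
with $\Ric>0$. So Theorem \ref{thm1} gives a classification.

\begin{corollary}\label{cor1}
For a finitely generated group $\Gamma$, the following are equivalent.
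\begin{enumerate}
\item $\Gamma$ is the fundamental group of a complete manifold with
$\Ric_f\ge0$ for some $f$.
\item $\Gamma$ is the fundamental group of a complete manifold with $\Ric>0$.
\item $\Gamma$ is virtually nilpotent.
\end{enumerate}
\end{corollary}

The two usual routes to such a theorem are closed. The number of orbit
points in a ball of radius $R$ can exceed $\exp(R^\alpha)$, for any
$\alpha<\frac12$. Also, the local Margulis lemma is false for $\Ric_f$. We
give examples of both in Section \ref{sec8}.

Our starting point is an idea from Lott's paper on optimal transport under
Ricci flow \cite{Lott}. There the entropy ${\mathcal E}$ becomes convex along
a transport once a potential term is added, and the second derivative of the
sum is the integral of a square, involving the Hessian of the velocity
potential. Lott also shows that the squared Hessian is the rate at which the
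heat flow contracts the transport cost \cite[Proposition 8]{Lott}, and that
it bounds $\frac1n({\mathcal E}')^2$ from above, where $n=\dim(M)$
\cite[Proof of Proposition 5]{Lott}.

A manifold with $\Ric_f\ge 0$ can be viewed as an $n$-dimensional
supersolution of the Ricci flow that moves along $\nabla f$. The pattern just
described persists, with $\int f$ as the potential term. This lets us use the
number $n$, although the weighted manifold need not satisfy any
finite-dimensional curvature-dimension condition. We apply the resulting
inequality to a heat kernel and its own translate in time. The outcome is
that the entropy which the heat kernel acquires by passing to a covering
space is $o(\sqrt t)$; see Proposition \ref{prop2}.

This rate is used twice. First, it implies that the normal closure of an
element is generated by a controlled number of short conjugates. Second,
together with the structure theorem of Breuillard-Green-Tao \cite{BGT}, it
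yields a Margulis lemma in which an isometry counts as small if it nearly
preserves the heat kernel. We then produce small nontrivial elements by
taking iterated commutators.

We now describe the closest earlier work. For closed $M$, Lichnerowicz's
splitting theorem shows that $\pi_1(M)$ is virtually abelian
\cite{Lich,Lott2003}. For bounded $f$, polynomial growth was proved by
Wei-Wylie \cite{WW}, and Yang \cite{Yang} obtained the degree bound $n$.
Jaramillo \cite{Jaramillo} and Galloway-Khuri-Woolgar \cite{GKW} treated
almost nonnegative Bakry-\'Emery curvature, with bounds on the potential or
the drift. For the unweighted Ricci tensor, the strongest result is the
Margulis lemma of Kapovitch-Wilking \cite{KW}.

Several ideas below are borrowed. Wasserstein contraction under a
supersolution of the Ricci flow is due to McCann-Topping \cite{MT}.
Contraction inequalities with an entropy remainder appear in work of
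Bolley-Gentil-Guillin \cite{BGG}, under a finite-dimensional
curvature-dimension condition. A square-root exponent appears in the volume
estimate of Munteanu-Sesum for steady solitons \cite{MS}. Lemma \ref{lem1} is
a weighted form of Bamler's concentration estimate \cite{Bamler}. The
counting argument in Corollary \ref{cor3} goes back to Milnor
\cite{Milnor2}. Section \ref{sec6} adapts the commutator argument of
Zassenhaus and Margulis to a space of solutions of the heat equation. This
space is nearly finite-dimensional, in the spirit of Kleiner's proof of
Gromov's theorem \cite{Kleiner}.

The paper is arranged as follows. Section \ref{sec2} collects estimates for
the weighted heat kernel. In Section \ref{sec3} we derive the contraction
inequality from the convexity of the entropy. Section \ref{sec4} applies it
to coverings. The Margulis lemma is in Section \ref{sec5} and the commutator
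construction is in Section \ref{sec6}. We prove Theorem \ref{thm1} in Section
\ref{sec7} and give the examples in Section \ref{sec8}.

\section{The weighted heat kernel}\label{sec2}

In this section we recall some known facts about the heat flow and prove two
estimates whose constants depend only on the dimension.

Until Section \ref{sec7}, $(M,g)$ is a complete connected $n$-dimensional
Riemannian manifold with $\Ric_f\ge0$. Put
\[
\m=e^{-f}\dvol,\qquad \Delta_f=\Delta-\langle\nabla f,\nabla\cdot\rangle,
\qquad P_t=e^{t\Delta_f}.
\]
Write $P_t\phi(y)=\int\phi\,dp_t(y)$. Then $p_t(y)$ is a probability measure,
with a positive symmetric density $k_t(y,\cdot)$ relative to $\m$. We fix
$x\in M$, put $\nu_t=p_t(x)$, and let $X_t$ be the diffusion with generator
$\Delta_f$ that starts at $x$. Thus $X_t$ has law $\nu_t$.

Wang's Harnack inequality \cite{Wang} says that for bounded Borel $\phi$,
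\begin{equation}\label{harnack}
(P_t\phi(y))^2\le e^{d(y,y')^2/2t}\,P_t(\phi^2)(y').
\end{equation}
Applying it to truncations of $dp_t(y)/dp_t(y')$ and using Jensen's
inequality gives
\begin{equation}\label{kl}
\KL(p_t(y)\,\|\,p_t(y'))\le\frac{d(y,y')^2}{2t},
\end{equation}
where $\KL$ denotes relative entropy.

Let $P_2(M)$ be the probability measures with finite second moment, with the
Wasserstein metric $W_2$. If $\mu=\rho\dvol\in P_2(M)$ then put
\[
{\mathcal E}_f(\mu)=\int_M(\log\rho+f)\,d\mu\in(-\infty,\infty].
\]
For $\mu_0\in P_2(M)$, its heat flow is $\mu_t=\int p_t(y)\,d\mu_0(y)$. We
use the following facts \cite{AGMR,DS}. For $t>0$ the measure $\mu_t$ lies in
$P_2(M)$ and ${\mathcal E}_f(\mu_t)$ is finite. For two heat flows,
$W_2(\mu_t,\mu'_t)$ is nonincreasing in $t$. Finally, if $\sigma\in P_2(M)$
has finite entropy then for all $t>0$,
\begin{equation}\label{evi}
\frac12\frac{d^+}{dt}W_2(\mu_t,\sigma)^2\le
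{\mathcal E}_f(\sigma)-{\mathcal E}_f(\mu_t),
\end{equation}
where $\frac{d^+}{dt}$ is the upper right derivative.

\begin{lemma}\label{lem1}
Let $Y$ and $Y'$ be independent, with laws $p_t(y)$ and $p_t(y')$. Then
\begin{equation}\label{conc}
\E\,e^{d(Y,Y')^2/16t}\le 2^{5n/8}\,e^{d(y,y')^2/8t}.
\end{equation}
If $y=y'$ then $\E\,d(Y,Y')^2\le7nt$.
\end{lemma}

\begin{proof}
Let $\Delta_f^{(2)}$ be the sum of the operators $\Delta_f$ on the two
factors of $M\times M$. Let $\eta:[0,d]\to M$ be a minimizing unit speed
geodesic between two distinct points, with parallel normal frame
$\{e_i\}_{i=1}^{n-1}$. We use the fields $\cos(\pi s/2d)\,e_i$ and
$\sin(\pi s/2d)\,e_i$ in the second variation formula. The two drift terms
add up to $-\int_0^d\Hess f(\eta',\eta')\,ds$. Hence
\[
\Delta_f^{(2)}d\le\frac{(n-1)\pi^2}{4d}-\int_0^d\Ric_f(\eta',\eta')\,ds
\]
in the barrier sense, and so
$\Delta_f^{(2)}d^2\le\frac{(n-1)\pi^2}{2}+4\le5n$. On the diagonal the
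left-hand side is $4n$. As $|\nabla d^2|^2=8d^2$ on $M\times M$, the function
\[
\Phi_s=(t+s)^{-5n/8}\exp\left(\frac{d^2}{8(t+s)}\right)
\]
satisfies $(\partial_s+\Delta_f^{(2)})\Phi_s\le0$. It is locally semiconcave,
so this also holds distributionally. Since $\Phi_s\ge0$, it is a
supermartingale along the diffusion on $M\times M$. Comparing $s=0$ with
$s=t$ gives (\ref{conc}). The last claim follows from Jensen's inequality,
as $10\log2<7$.
\end{proof}

\begin{lemma}\label{lem2}
There is an integer $C_1=C_1(n)$ such that for each $t\ge2$, one can find at
most $t^{C_1}$ disjoint Borel sets of diameter at most $1$ whose union has
$\nu_t$-measure at least $0.99$.
\end{lemma}

\begin{proof}
Let $0<\tau\le t/2$. We have $p_{2\tau}(z)=\int p_\tau(y')\,dp_\tau(z)(y')$,
and $\KL$ is convex in its second argument. So (\ref{kl}) and Lemma
\ref{lem1} give
\[
\E\log\frac{k_\tau(X_{t-\tau},X_t)}{k_{2\tau}(X_{t-2\tau},X_t)}
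=\E\,\KL\big(p_\tau(X_{t-\tau})\,\|\,p_{2\tau}(X_{t-2\tau})\big)
\le\frac{7n\tau}{2\tau}\le4n.
\]
Put $\epsilon=\frac1{200}$. Let $j$ be the least positive integer for which
$\delta=2^{-j}t$ satisfies $64\cdot7n\delta\le\epsilon$. Then
$j\le C(n)\log t$. Summing over $\tau=t/2,t/4,\ldots,\delta$ gives
\[
\E\,\KL(p_\delta(X_{t-\delta})\,\|\,\nu_t)\le4nj.
\]
So with probability at least $1-\epsilon$, the point $z=X_{t-\delta}$
satisfies $\KL(p_\delta(z)\|\nu_t)\le4nj/\epsilon$.

By Lemma \ref{lem1} and Chebyshev's inequality, for each $z$ there is an open
ball $B$ of radius $\frac18$ with $p_\delta(z)(B)\ge1-\epsilon$. Since
\[
\KL(p_\delta(z)\,\|\,\nu_t)\ge p_\delta(z)(B)\log\frac1{\nu_t(B)}-\log2,
\]
for $z$ as above we obtain $\nu_t(B)\ge t^{-C_1}$, with $C_1=C_1(n)$. Hence
\[
G=\{y:\nu_t(B(y,1/4))\ge t^{-C_1}\}
\]
has $\nu_t(G)\ge1-2\epsilon$. A maximal $\frac12$-separated subset of $G$ has
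at most $t^{C_1}$ points. The balls of radius $\frac12$ around them cover
$G$. Making these balls disjoint proves the lemma.
\end{proof}

\section{Convexity of the entropy and contraction}\label{sec3}

In this section we show that the heat flow contracts $W_2$ at a rate that is
bounded below in terms of the \emph{unweighted} entropy
${\mathcal E}(\rho\dvol)=\int\rho\log\rho\,\dvol$.

We begin with the formal calculation. If $c(s)$ is a smooth Wasserstein
geodesic with velocity $\nabla\phi$ then
$\frac{d}{ds}{\mathcal E}(c)=-\int\Delta\phi\,dc$, and
\begin{equation}\label{formal}
\frac{d^2}{ds^2}\left({\mathcal E}(c)+\int_Mf\,dc\right)
=\int_M\left(|\Hess\phi|^2+\Ric_f(\nabla\phi,\nabla\phi)\right)dc
\ge\frac1n\left(\frac{d{\mathcal E}(c)}{ds}\right)^2;
\end{equation}
compare \cite[Section 2]{Lott}. The potential term is needed on the left, but
it is absent on the right. When the endpoints of $c$ move by the heat flow,
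$\frac12W_2^2$ decreases at the rate given by the $s$-integral of the
left-hand side. We therefore expect the difference of the values of
${\mathcal E}$ along two heat flows to be square-integrable in time.

We do not know that $f$ is integrable with respect to the measures in
question. So we state the result with a truncation of $\log\rho$, and give a
Lagrangian proof.

\begin{proposition}\label{prop1}
Let $\mu_t=\rho_t\dvol$ and $\mu'_t=\rho'_t\dvol$ be the heat flows of
$\mu_0,\mu'_0\in P_2(M)$. There is a measurable function
$a:(0,\infty)\to[0,\infty]$ with
\begin{equation}\label{a2}
\int_0^\infty a(t)^2\,dt\le\frac n2\,W_2(\mu_0,\mu'_0)^2
\end{equation}
such that for all $t>0$ and all bounded $1$-Lipschitz functions
$\theta:\R\to\R$,
\begin{equation}\label{theta}
\left|\int_M\theta(\log\rho_t)\,d\mu_t-\int_M\theta(\log\rho'_t)\,d\mu'_t
\right|\le a(t).
\end{equation}
\end{proposition}

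\begin{proof}
Put $a(t)^2=-\frac n2\frac{d^+}{dt}W_2(\mu_t,\mu'_t)^2$. Then (\ref{a2})
holds because $W_2(\mu_t,\mu'_t)$ is nonincreasing.

Fix $t>0$. Let $\sigma_s=(F_s)_*\mu_t$, $s\in[0,1]$, be the displacement
interpolation from $\mu_t$ to $\mu'_t$. We use the Jacobian formulas of
\cite{CMS}; for noncompact $M$ see \cite{FG} and
\cite[Chapters 11 and 14]{Villani}. Each $\sigma_s$ is absolutely continuous,
say $\sigma_s=\varrho_s\dvol$. For $\mu_t$-almost every $y$, the curve
$\eta(s)=F_s(y)$ is a geodesic, and the logarithm $q(s)$ of the Riemannian
Jacobian of $F_s$ at $y$ is a smooth function on $[0,1]$ with
\[
q(0)=0,\qquad q''+\tfrac1n(q')^2+\Ric(\eta',\eta')\le0.
\]
For each $s$, we have $q(s)=\log\rho_t(y)-\log\varrho_s(F_s(y))$ almost
everywhere. Put $\psi(s)=q(s)-f(\eta(s))$. Then
\begin{equation}\label{psi}
\psi''\le-\tfrac1n(q')^2,
\end{equation}
which is the pointwise form of (\ref{formal}). In particular
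${\mathcal E}_f(\sigma_s)$ is finite, and
\[
{\mathcal E}_f(\sigma_s)={\mathcal E}_f(\mu_t)-\int_M(\psi(s)-\psi(0))\,d\mu_t.
\]

Let $0<s<\frac12$. For $h\ge0$, the triangle and Cauchy-Schwarz inequalities
give
\[
W_2(\mu_{t+h},\mu'_{t+h})^2\le
\frac{W_2(\mu_{t+h},\sigma_s)^2}{s}
+\frac{W_2(\sigma_s,\sigma_{1-s})^2}{1-2s}
+\frac{W_2(\sigma_{1-s},\mu'_{t+h})^2}{s},
\]
with equality when $h=0$. From (\ref{evi}) and (\ref{psi}),
\begin{align*}
-\frac{a(t)^2}{n}
&\le\frac1s\left({\mathcal E}_f(\sigma_s)-{\mathcal E}_f(\mu_t)
+{\mathcal E}_f(\sigma_{1-s})-{\mathcal E}_f(\mu'_t)\right)\\
&=\frac1s\int_M\int_0^1\min(u,s,1-u)\,\psi''(u)\,du\,d\mu_t\\
&\le-\frac1n\int_M\int_0^1\frac{\min(u,s,1-u)}{s}\,q'(u)^2\,du\,d\mu_t.
\end{align*}
Letting $s\to0$ and using monotone convergence,
\[
a(t)^2\ge\int_M\int_0^1(q')^2\,du\,d\mu_t\ge\int_Mq(1)^2\,d\mu_t
=\int_M\left(\log\rho_t-\log\rho'_t\circ F_1\right)^2d\mu_t.
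\]
Since $(F_1)_*\mu_t=\mu'_t$, this implies (\ref{theta}).
\end{proof}

\section{The entropy of a covering}\label{sec4}

In this section we apply Proposition \ref{prop1} to translates of the heat
kernel, first in time and then by a group of isometries.

In Sections \ref{sec4}--\ref{sec6}, $\Gamma$ is a finitely generated group
that acts freely and properly discontinuously on $M$, preserving $g$ and $f$.
Let $S$ be a finite symmetric generating set containing $1$. Put
$\ell=\max_{s\in S}d(x,sx)$, so that $d(x,\gamma x)\le k\ell$ for
$\gamma\in S^k$. The quotient $\overline M=M/\Gamma$ is complete and has
$\Ric_f\ge0$.

Write $\nu_t=\rho_t\dvol$. Its pushforward $\overline\nu_t$ is a heat kernel
measure on $\overline M$. We regard the Riemannian density of
$\overline\nu_t$ as the $\Gamma$-invariant function
$\overline\rho_t=\sum_{\gamma\in\Gamma}\rho_t\circ\gamma$ on $M$.

\begin{definition}
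For $t>0$, put $\iota_t=\log(\overline\rho_t/\rho_t)\ge0$ and
$H(t)=\int_M\iota_t\,d\nu_t$.
\end{definition}

Thus $H(t)$ is the entropy of $X_t$ given its image in $\overline M$. It is
finite, since it equals
${\mathcal E}_f(\overline\nu_t)-{\mathcal E}_f(\nu_t)$.

\begin{lemma}\label{lem3}
For $0<t<t'$, the random variable $Z=\iota_{t'}(X_{t'})-\iota_t(X_t)$
satisfies $\E\,e^{-Z}=1$. In particular, $H$ is nondecreasing.
\end{lemma}

\begin{proof}
Put $r_t=e^f\rho_t$ and $\overline r_t=e^f\overline\rho_t$. Since $\Gamma$
commutes with the heat flow, $P_{t'-t}\overline r_t=\overline r_{t'}$. Hence
\[
\E\,e^{-Z}=\int_M\int_M\overline r_t(y)\,k_{t'-t}(y,w)\,
\frac{r_{t'}(w)}{\overline r_{t'}(w)}\,d\m(y)\,d\m(w)=\int_Mr_{t'}\,d\m=1.
\]
By Jensen's inequality, $H(t')-H(t)=\E Z\ge0$.
\end{proof}

\begin{proposition}\label{prop2}
As $t\to\infty$, we have $H(t)=o(\sqrt t)$.
\end{proposition}

\begin{proof}
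Put $\theta_R(u)=\max(-R,\min(u,R))$. By dominated convergence,
\[
H(t)=\lim_{R\to\infty}\left(
\int_{\overline M}\theta_R(\log\overline\rho_t)\,d\overline\nu_t
-\int_M\theta_R(\log\rho_t)\,d\nu_t\right).
\]
Apply Proposition \ref{prop1} on $M$ to the heat flows $\nu_t$ and
$\nu_{t+1}$, and on $\overline M$ to $\overline\nu_t$ and
$\overline\nu_{t+1}$. This gives $H(t+1)-H(t)\le b(t)$ for some
$b\in L^2(0,\infty)$. Therefore
\[
H(T)\le\int_T^{T+1}H(t)\,dt\le\int_1^2H(t)\,dt+\int_1^Tb(t)\,dt.
\]
The last integral is $o(\sqrt T)$, because $b\in L^2$.
\end{proof}

\begin{corollary}\label{cor2}
As $k\to\infty$, we have $\log|S^k|=o(\sqrt k)$.
\end{corollary}

\begin{proof}
Apply Proposition \ref{prop1} with $\mu_0=\delta_x$, and with $\mu'_0$ the
uniform measure on $S^kx$. Then $W_2(\mu_0,\mu_0')\le k\ell$. The measure
$\mu'_t$ projects to $\overline\nu_t$, and its density satisfies
$\rho'_t\le\overline\rho_t/|S^k|$. Since $\theta_R$ is nondecreasing,
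\[
a(t)\ge\int_M\left(\theta_R(\log\rho_t)
-\theta_R(\log\overline\rho_t-\log|S^k|)\right)d\nu_t.
\]
Letting $R\to\infty$ gives $a(t)\ge\log|S^k|-H(t)$. From (\ref{a2}) and the
monotonicity of $H$, for all $T>0$,
\[
\log|S^k|\le H(T)+k\ell\sqrt{\frac n{2T}}.
\]
Take $T=\lambda k$. By Proposition \ref{prop2},
$\limsup_{k\to\infty}k^{-1/2}\log|S^k|\le\ell\sqrt{n/2\lambda}$. Now let
$\lambda\to\infty$.
\end{proof}

The next argument needs the full strength of Corollary \ref{cor2}. A bound of
the form $O(\sqrt k)$ would not suffice for it.

\begin{corollary}\label{cor3}
For all sufficiently large $L$ and all $\beta\in S^L$, the normal closure of
$\beta$ in $\Gamma$ is generated by at most $L$ elements of the form
$\gamma\beta\gamma^{-1}$, with $\gamma\in S^L$.
\end{corollary}

\begin{proof}
We can assume that $\beta\ne1$. Put $\beta_1=\beta$. If
$\langle\beta_1,\ldots,\beta_j\rangle$ is not normal then some
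$s\beta_is^{-1}$, with $s\in S$ and $i\le j$, lies outside of it. Call this
element $\beta_{j+1}$. Inductively, $\beta_j=\gamma_j\beta\gamma_j^{-1}$ with
$\gamma_j\in S^{j-1}$.

Suppose that the process reaches $\beta_L$. The $2^L$ products
$\beta_1^{e_1}\cdots\beta_L^{e_L}$, with $e_j\in\{0,1\}$, lie in $S^{3L^2}$.
They are distinct. Indeed, if two of them were equal, and $j$ were the last
index at which their exponents differ, then $\beta_j$ would lie in
$\langle\beta_1,\ldots,\beta_{j-1}\rangle$. Hence
$L\log2\le\log|S^{3L^2}|$. By Corollary \ref{cor2}, this fails for large $L$.
\end{proof}

\section{A Margulis lemma for the heat kernel}\label{sec5}

In this section we show that isometries which move the heat kernel by a
polynomially small amount generate a virtually nilpotent group.

\begin{definition}
For $\gamma\in\Gamma$ and $t>0$, put
$|\gamma|_t=\sup_B|\nu_t(\gamma B)-\nu_t(B)|$, where $B$ ranges over the
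Borel subsets of $M$. For $y\in M$ and $r>0$, put
\[
\Gamma_r(y)=\{\gamma\in\Gamma:d(y,\gamma y)\le r\},\qquad
N_r(y)=|\Gamma_r(y)|.
\]
\end{definition}

We have $|\gamma^{-1}|_t=|\gamma|_t$ and
$|\gamma\gamma'|_t\le|\gamma|_t+|\gamma'|_t$. Since the heat flow contracts
total variation, $|\gamma|_t$ is nonincreasing in $t$. The function $N_r$ is
finite and $\Gamma$-invariant.

\begin{proposition}\label{prop3}
Put $D=2C_1+2$. The following holds for all sufficiently large $t$. If
$T\subset\Gamma$ has at most $t$ elements, and $|\gamma|_t\le t^{-D}$ for all
$\gamma\in T$, then $\langle T\rangle$ is virtually nilpotent.
\end{proposition}

The proof uses the following result, along with two lemmas.

\begin{theorem}\label{thmBGT}
\cite[Theorem 1.6 and Corollary 1.7]{BGT}
For each $K\ge1$ there is a number $c(K)$ with the following property. If $A$
is a finite symmetric subset of a group, with $1\in A$ and $|A^2|\le K|A|$,
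then $A$ is covered by at most $c(K)$ left cosets of a virtually nilpotent
subgroup.
\end{theorem}

\begin{lemma}\label{lem4}
For all sufficiently large $t$ there is some $t'\in[t,2t]$ such that
\begin{equation}\label{good}
\nu_{t'}\left\{y:N_{t^{1/4}}(y)\le t^{C_1+1}N_1(y)\right\}\ge0.9.
\end{equation}
\end{lemma}

\begin{proof}
Put $R=t^{1/4}$. The interval $[t,2t]$ contains at least $\frac12\sqrt t$
consecutive intervals of length $R^2$. By Proposition \ref{prop2}, if $t$ is
large then one of them, say $[t',t'']$, has $H(t'')-H(t')\le1$. We establish
three inequalities, each of which holds with high probability.

First, let $Q_1,\ldots,Q_N$ be the sets given by Lemma \ref{lem2} at time
$t'$, so that $N\le(2t)^{C_1}$. An orbit $\Gamma w$ meets $Q_i$ in at most
$N_1(w)$ points. Hence
\[
\int_{Q_i}\frac{e^{\iota_{t'}}}{N_1}\,d\nu_{t'}
=\int_{Q_i}\frac{\overline\rho_{t'}}{N_1}\,\dvol
\le\int_{\overline M}\overline\rho_{t'}\,\dvol=1.
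\]
Summing over $i$ and using Markov's inequality, with probability at least
$0.98$ we have
\begin{equation}\label{i1}
\iota_{t'}(X_{t'})\le\log N_1(X_{t'})+\log(100N).
\end{equation}

Second, put $Z=\iota_{t''}(X_{t''})-\iota_{t'}(X_{t'})$. Then $\E Z\le1$,
and Lemma \ref{lem3} gives $\E Z_-\le1$. So $\E Z_+\le2$, and with
probability at least $0.99$,
\begin{equation}\label{i2}
\iota_{t''}(X_{t''})\le\iota_{t'}(X_{t'})+200.
\end{equation}

Third, fix $y\in M$ and put $W=\{w:\iota_{t''}(w)<\log N_R(y)-10\}$. The
function $e^{-\iota_{t''}}$ sums to $1$ over each orbit. So each orbit meets
$W$ in at most $e^{-10}N_R(y)$ points, and
\[
\sum_{\gamma\in\Gamma_R(y)}p_{R^2}(\gamma y)(W)
=\int_M\left|\{\gamma\in\Gamma_R(y):\gamma w\in W\}\right|dp_{R^2}(y)(w)
\le e^{-10}N_R(y).
\]
Thus $p_{R^2}(\gamma y)(W)\le e^{-10}$ for some $\gamma\in\Gamma_R(y)$. By
(\ref{harnack}), $p_{R^2}(y)(W)^2\le e^{1/2-10}<10^{-4}$. Conditioning on
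$X_{t'}=y$, we conclude that with probability at least $0.99$,
\begin{equation}\label{i3}
\log N_R(X_{t'})\le\iota_{t''}(X_{t''})+10.
\end{equation}

Adding (\ref{i1}), (\ref{i2}) and (\ref{i3}) shows that
$N_R(X_{t'})\le100e^{210}(2t)^{C_1}N_1(X_{t'})$ with probability at least
$0.96$. This proves the lemma.
\end{proof}

The next lemma is a standard consequence of the Nash inequality on an
infinite graph. We include the proof to record the dependence on $|T|$.

\begin{lemma}\label{lem5}
Let $\Lambda$ be a group generated by a finite nonempty set $T$, and let $G$
be a subgroup of infinite index. Put
$\omega=\frac12\delta_1+\frac1{4|T|}\sum_{\gamma\in T}
(\delta_\gamma+\delta_{\gamma^{-1}})$. Then for all $k\ge1$ and
$\gamma\in\Lambda$,
\[
\omega^{*2k}(\gamma G)\le4\sqrt{|T|/k}.
\]
\end{lemma}

\begin{proof}
Let $Q$ be the Markov operator of $\omega$ on $\ell^2(\Lambda/G)$. It is
symmetric and $0\le Q\le1$. Fix a coset $v$. Put $h_j=Q^j\delta_v$,
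$u_j=\|h_j\|_2^2$ and $m_j=\max h_j\ge u_j$. Fewer than $2/m_j$ cosets have
$h_j>m_j/2$. The Schreier graph is infinite and connected, so there is a
simple path with at most $2/m_j$ edges from a maximum point to a point where
$h_j\le m_j/2$. Keeping only the edges of this path,
\[
u_j-u_{j+1}\ge\langle(1-Q)h_j,h_j\rangle
\ge\frac1{4|T|}\cdot\frac{(m_j/2)^2}{2/m_j}\ge\frac{u_j^3}{32|T|}.
\]
Hence $u_{j+1}^{-2}\ge u_j^{-2}+\frac1{16|T|}$ and
$u_k\le4\sqrt{|T|/k}$. Finally,
$\omega^{*2k}(\gamma G)=\langle Q^k\delta_G,Q^k\delta_{\gamma G}\rangle$, and
the Cauchy-Schwarz inequality finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop3}]
Suppose that $\Lambda=\langle T\rangle$ is not virtually nilpotent. Take $t'$
from Lemma \ref{lem4}. Let $Q_1,\ldots,Q_N$ be the sets given by Lemma
\ref{lem2} at time $t'$, and let $U$ be their union. Put
$k=\lfloor t^D/100\rfloor$ and let $\omega$ be as in Lemma \ref{lem5}.

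Each $\gamma$ in the support of $\omega^{*k}$ has $|\gamma|_{t'}\le0.01$, and
so $\nu_{t'}(\gamma^{-1}U)\ge0.98$. By Fubini's theorem, the points $y$ with
\begin{equation}\label{half}
\omega^{*k}\{\gamma:\gamma y\in U\}\ge\tfrac12
\end{equation}
form a set of $\nu_{t'}$-measure at least $0.96$. Choose such a point $y$
that also lies in the set (\ref{good}).

Let $\gamma$ and $\gamma'$ be independent, with law $\omega^{*k}$. By
(\ref{half}) and the Cauchy-Schwarz inequality, the points $\gamma y$ and
$\gamma'y$ lie in the same set $Q_i$ with probability at least $1/4N$. When
they do, $\gamma^{-1}\gamma'\in\Gamma_1(y)$. As $\omega$ is symmetric,
\begin{equation}\label{lower}
\omega^{*2k}(\Gamma_1(y))\ge\tfrac14(2t)^{-C_1}.
\end{equation}

On the other hand, if $t$ is large then at least $\frac15\log_2t$ doublings
of the radius fit between $1$ and $t^{1/4}$. By the inequality in
(\ref{good}), there is some $r\ge1$ with $N_{2r}(y)\le KN_r(y)$, where
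$K=2^{5(C_1+1)}$. Since $\Gamma_r(y)^2\subset\Gamma_{2r}(y)$, Theorem
\ref{thmBGT} applies to $\Gamma_r(y)$. So $\Gamma_1(y)$ is covered by at most
$c(K)$ left cosets of a virtually nilpotent subgroup $G\subset\Gamma$. The
subgroup $G\cap\Lambda$ has infinite index in $\Lambda$, because $\Lambda$ is
not virtually nilpotent. By Lemma \ref{lem5},
\[
\omega^{*2k}(\Gamma_1(y))\le4c(K)\sqrt{t/k}\le50\,c(K)\,t^{-C_1-\frac12}.
\]
For large $t$, this contradicts (\ref{lower}).
\end{proof}

\section{Commutators}\label{sec6}

In this section we find a nontrivial element all of whose short conjugates
satisfy the hypothesis of Proposition \ref{prop3}. We measure the size of an
isometry by its effect on solutions of the heat equation. Taking a commutator
multiplies the sizes, at the cost of a longer time interval.

Let $\Gamma$ act on bounded Borel functions by
$\gamma\phi=\phi\circ\gamma^{-1}$, and extend this to the group ring
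$\R\Gamma$. The action commutes with $P_t$.

\begin{definition}
Put ${\mathcal H}_i=L^2(M,\nu_{9^i})$. For $i<j$ and $A\in\R\Gamma$, let
$\|A\|_{i,j}\in[0,\infty]$ be the norm of
\[
A\circ P_{9^j-9^i}:{\mathcal H}_j\longrightarrow{\mathcal H}_i,
\]
computed on bounded functions.
\end{definition}

Jensen's inequality and the semigroup property give
\begin{equation}\label{mult}
\|1\|_{i,j}\le1,\qquad\|AB\|_{i,k}\le\|A\|_{i,j}\,\|B\|_{j,k}.
\end{equation}
In particular, $\|A\|_{i,j}$ does not increase when the interval $[i,j]$ is
enlarged. For a Borel set $B$ and $t=9^j$, we have
\[
\nu_t(\gamma B)-\nu_t(B)=\int_M(\gamma-1)P_{9^j-9^i}1_B\,d\nu_{9^i}.
\]
Hence
\begin{equation}\label{tv}
|\gamma|_{9^j}\le\|\gamma-1\|_{i,j}.
\end{equation}

\begin{lemma}\label{lem6}
There is a constant $C_0=C_0(n)\ge1$ such that if $d(x,\gamma x)\le3^i$ then
the operator $\gamma\circ P_{9^{i+1}-9^i}:{\mathcal H}_{i+1}\to{\mathcal H}_i$
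has Hilbert-Schmidt norm at most $C_0$. In particular,
$\|\gamma\|_{i,i+1}\le C_0$.
\end{lemma}

\begin{proof}
Put $t=9^i$. By (\ref{harnack}),
$e^{-d(y,y')^2/16t}(P_{8t}\phi(y))^2\le P_{8t}(\phi^2)(y')$. Integrating in
$y'$ against $\nu_t$ and using Jensen's inequality gives
\[
(P_{8t}\phi(y))^2\le\|\phi\|_{{\mathcal H}_{i+1}}^2
\int_Me^{d(y,y')^2/16t}\,d\nu_t(y').
\]
This bounds the squared norm of the functional $\phi\mapsto P_{8t}\phi(y)$ on
${\mathcal H}_{i+1}$. The squared Hilbert-Schmidt norm in question is the
integral of that squared norm against $p_t(\gamma^{-1}x)$. By (\ref{conc}) it
is at most $2^{5n/8}e^{1/8}$.
\end{proof}

\begin{lemma}\label{lem7}
For each $\epsilon>0$ there is an integer $J=J(n,\epsilon)$ such that for
every $i$, the set $\Gamma_{3^i}(x)$ can be divided into at most $J$ classes,
with $\|\gamma-\gamma'\|_{i,i+3}\le\epsilon$ whenever $\gamma$ and $\gamma'$
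are in the same class.
\end{lemma}

\begin{proof}
The operator ${\mathcal H}_{i+3}\to{\mathcal H}_i$ associated to $\gamma$
factors as $UV_\gamma U'$. Here $U:{\mathcal H}_{i+1}\to{\mathcal H}_i$ and
$U':{\mathcal H}_{i+3}\to{\mathcal H}_{i+2}$ are heat operators that do not
depend on $\gamma$, and $\|V_\gamma\|=\|\gamma\|_{i+1,i+2}\le C_0$. The
operators $U$ and $U'$ are contractions with Hilbert-Schmidt norm at most
$C_0$. Truncating their singular value decompositions gives contractions
$U_r$ and $U'_r$ of rank at most $r$, within $C_0/\sqrt r$ of $U$ and $U'$.

Choose $r$ so that $2C_0^2/\sqrt r\le\epsilon/4$. Then $UV_\gamma U'$ is
within $\epsilon/4$ of $U_rV_\gamma U'_r$. The latter operators all lie in
the ball of radius $C_0$ in a normed space of dimension at most $r^2$. That
ball is covered by $(1+8C_0/\epsilon)^{r^2}$ balls of radius $\epsilon/4$.
\end{proof}

\begin{proposition}\label{prop4}
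Suppose that $\Gamma$ is nontrivial and that each of its nontrivial conjugacy
classes is infinite. Let $D>0$. There are arbitrarily large integers $L$ for
which one can find $t\ge L$ and $\beta\in S^L\setminus\{1\}$ with
\[
|\gamma\beta\gamma^{-1}|_t\le t^{-D}\qquad\text{for all }\gamma\in S^L.
\]
\end{proposition}

\begin{proof}
Define $\epsilon$ by $2C_0^2\epsilon=9^{-11D}$, and take $J$ from Lemma
\ref{lem7}. Let $m$ be a large integer and put $L=2^m(1+4J^2)$. We can assume
that $L\ell\le3^m$. Then Lemmas \ref{lem6} and \ref{lem7} apply to all
elements of $S^L$ and all indices $i\ge m$.

For $0\le r\le m$, put $i_r=6m+1-5r$ and $j_r=6m+2+4r$. We construct
nontrivial elements $\beta_r$, of word length at most $2^r(1+4J^2)-4J^2$,
such that
\begin{equation}\label{ind}
\|\beta_r-1\|_{i_r,j_r}\le(C_0+1)\,9^{-11Dr}.
\end{equation}
For $\beta_0$ we take any nontrivial element of $S$.

Suppose that $\beta_r$ has been constructed, with $r<m$. Write $i=i_r$ and
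$j=j_r$. By Lemma \ref{lem7}, we can divide $S^{J^2}$ into at most $J^2$
classes so that any two elements $\gamma,\gamma'$ of one class satisfy
\[
\|\gamma'-\gamma\|_{i-3,i}\le\epsilon,\qquad
\|\gamma'-\gamma\|_{j+1,j+4}\le\epsilon.
\]
For such a pair, put $\alpha=\gamma^{-1}\gamma'$. Since
$\alpha-1=\gamma^{-1}(\gamma'-\gamma)$, Lemma \ref{lem6} and (\ref{mult})
give
\begin{equation}\label{alpha}
\|\alpha-1\|_{i-4,i}\le C_0\epsilon,\qquad
\|\alpha-1\|_{j,j+4}\le C_0\epsilon.
\end{equation}

Let $\Gamma'$ be the subgroup generated by all of these elements $\alpha$.
Then $S^{J^2}$ meets at most $J^2$ left cosets of $\Gamma'$. In an infinite
connected graph, a ball of radius $J^2$ has more than $J^2$ vertices. So
$\Gamma'$ has finite index. The centralizer of $\beta_r$ has infinite index,
so one of the elements $\alpha$ does not commute with $\beta_r$. Using it,
put
\[
\beta_{r+1}=(\beta_r\alpha)^{-1}\alpha\beta_r\ne1.
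\]
The word length of $\beta_{r+1}$ is at most twice that of $\beta_r$ plus
$4J^2$, as required. In the group ring,
\[
\beta_{r+1}-1=(\beta_r\alpha)^{-1}
\big((\alpha-1)(\beta_r-1)-(\beta_r-1)(\alpha-1)\big).
\]
By (\ref{mult}) and (\ref{alpha}), each of the two products in parentheses
has $\|\cdot\|_{i-4,j+4}$-norm at most $C_0\epsilon\|\beta_r-1\|_{i,j}$. We
use the first inequality in (\ref{alpha}) for the first product and the
second inequality for the second. Also $\beta_r\alpha\in S^L$ and
$i-5\ge m$, so $\|(\beta_r\alpha)^{-1}\|_{i-5,i-4}\le C_0$. Hence
\[
\|\beta_{r+1}-1\|_{i-5,j+4}\le2C_0^2\epsilon\,\|\beta_r-1\|_{i,j},
\]
which gives (\ref{ind}) for $r+1$.

Put $\beta=\beta_m$ and $t=9^{10m+3}$. Note that $i_m=m+1$ and
$j_m=10m+2$. For $\gamma\in S^L$, we have
$\gamma\beta\gamma^{-1}-1=\gamma(\beta-1)\gamma^{-1}$. From (\ref{tv}),
(\ref{mult}) and Lemma \ref{lem6},
\[
|\gamma\beta\gamma^{-1}|_t\le\|\gamma\beta\gamma^{-1}-1\|_{m,10m+3}
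\le C_0^2(C_0+1)\,9^{-11Dm}.
\]
If $m$ is large then this is at most $t^{-D}$, and $t\ge L$.
\end{proof}

\section{Virtual nilpotence}\label{sec7}

In this section we combine the preceding results.

\begin{proposition}\label{prop5}
Let $\Gamma$ be as in Section \ref{sec4}. If $\Gamma$ is nontrivial then it
has a nontrivial normal subgroup that is finitely generated and virtually
nilpotent.
\end{proposition}

\begin{proof}
Suppose first that some $\beta\ne1$ has a finite conjugacy class. This class
generates a normal subgroup, whose centralizer in $\Gamma$ has finite index.
So the subgroup is finitely generated and virtually abelian.

Otherwise, apply Proposition \ref{prop4} with $D=2C_1+2$. Take $L$ so large
that Corollary \ref{cor3} holds, and that Proposition \ref{prop3} holds for
all $t\ge L$. We obtain $\beta\neq1$ and $t\ge L$. By Corollary \ref{cor3},
the normal closure of $\beta$ is generated by a set $T$ of at most $L\le t$
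conjugates $\gamma\beta\gamma^{-1}$, with $\gamma\in S^L$. These satisfy
$|\gamma\beta\gamma^{-1}|_t\le t^{-D}$. By Proposition \ref{prop3}, the normal
closure is virtually nilpotent.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Suppose that $\Lambda\subset\pi_1(M)$ is finitely generated and not virtually
nilpotent. Consider the normal subgroups $K$ of $\Lambda$ for which
$\Lambda/K$ is not virtually nilpotent. The union of a chain of such
subgroups is again one. Indeed, if the quotient by the union were virtually
nilpotent then it would be finitely presented. The union would then be
finitely generated as a normal subgroup, and so would equal a member of the
chain. By Zorn's lemma there is a maximal $K$. Put $\Gamma=\Lambda/K$. Then
$\Gamma$ is not virtually nilpotent, but each of its proper quotients is.

Let $\widetilde M$ be the universal cover. The manifold $\widetilde M/K$,
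with the lifts of $g$ and $f$, is complete and has $\Ric_f\ge0$. The group
$\Gamma$ acts on it as in Section \ref{sec4}. Proposition \ref{prop5} gives a
nontrivial normal subgroup $G\subset\Gamma$ that is finitely generated and
virtually nilpotent. The quotient $\Gamma/G$ is also finitely generated and
virtually nilpotent. Hence $\Gamma$ is virtually polycyclic. By Wolf's
theorem \cite{Wolf}, a virtually polycyclic group is either virtually
nilpotent or of exponential growth. Corollary \ref{cor2} excludes the second
alternative. So $\Gamma$ is virtually nilpotent, which is a contradiction.
\end{proof}

\begin{remark}
One cannot conclude that $\pi_1(M)$ itself is finitely generated. This fails
even when $f$ is constant, by the examples of Bru\`e-Naber-Semola \cite{BNS}.
\end{remark}

\begin{remark}
When $f$ is constant, Kapovitch-Wilking \cite{KW} bound the index and the
nilpotency length of the nilpotent subgroup in terms of $n$. Our proof gives
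no such bounds. We also do not treat drifts that are not gradients.
\end{remark}

\section{Examples}\label{sec8}

In this section we show why Theorem \ref{thm1} cannot be proved by counting
orbit points, or by a local argument.

\begin{example}
Fix $a\in(\frac12,1)$. For $r\in\R$, put
\[
B(r)=(1+r^2)^{-a/2},\qquad h(r)=\int_0^rB,\qquad v(r)=1+\int_r^\infty B^2.
\]
On $\R\times S^1$, take the complete metric $g=dr^2+e^{-2h}d\vartheta^2$, and
define $f=f(r)$ by $f'=-B-v$. The Gauss curvature is $B'-B^2$. The tensor
$\Ric_f$ is diagonal, with eigenvalues
\[
B'-B^2+f''=0,\qquad B'-B^2-Bf'=B'+vB\ge\tfrac12B.
\]
So $\Ric_f\ge0$, and $|\nabla f|$ is bounded. A loop based at $r=0$ can go
out to $r=R/3$, wind around $j$ times and return. Its length is at most $R$
if $2\pi|j|e^{-h(R/3)}\le R/3$. So on the universal cover,
$N_R\ge\exp(cR^{1-a})$ for some $c>0$ and all large $R$. Thus orbits need not
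have polynomial growth, even when the group is infinite cyclic.
\end{example}

\begin{example}
Let $(\Sigma,g_\Sigma)$ be a closed hyperbolic surface. On $\R\times\Sigma$,
put
\[
g=dr^2+\epsilon^2e^{-2r}g_\Sigma,\qquad f=r^2-cr.
\]
The eigenvalues of $\Ric_f$ are $0$ in the $r$-direction and
$c-2r-2-\epsilon^{-2}e^{2r}$ along $\Sigma$. Given $\epsilon$ and $R$, we can
choose $c$ so that $\Ric_f\ge0$ on $[-R,R]\times\Sigma$. At a point with
$r=0$, the surface group is generated by loops of length $O(\epsilon)$. Thus
nonnegativity of $\Ric_f$ on a ball, however large, does not imply a Margulis
lemma at its center with a constant that depends only on the dimension.
\end{example}

\end{document}
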